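\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Fourier--Jacobi coefficients on the ball]{Fourier--Jacobi coefficients of automorphic forms on complex hyperbolic lattices}
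\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any nonuniform lattice in $\SU(n,1)$, $n\geq 2$, and let $f$ be a nonzero automorphic form of positive weight on $\Gamma$ with algebraic Fourier--Jacobi coefficients. We show that, with finitely many exceptions, a prime occurs in the denominators of $f$ exactly when it \emph{fails to split completely} in the adjoint trace field of $\Gamma$. In particular, $\Gamma$ is \emph{arithmetic} if and only if finitely many primes occur.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
Let $n\geq 2$, and let $\SU(n,1)$ be the special unitary group of the form $|y'|^2-2\operatorname{Im}(y_0\overline{y}_n)$ on $V=\CC^{n+1}$, where $y=(y_0,y',y_n)$. The negative lines in $V$ are spanned by the vectors $(z,u,1)$ with $2\operatorname{Im}z>|u|^2$, and they make up the complex ball $\BB$. Let $\Gamma\subset\SU(n,1)$ be a nonuniform lattice. An \emph{automorphic form of weight $w\geq 1$} is a $\Gamma$-invariant holomorphic function on the cone of negative vectors that is homogeneous of degree $-w$.

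After passing to a subgroup of finite index we may take $\Gamma$ to be neat, so that it is torsion free and its cusp stabilizers are unipotent. After conjugating, $z=i\infty$ is a cusp and the center of its stabilizer $\Gamma_\infty$ is generated by $z\mapsto z+1$. Every automorphic form then has a \emph{Fourier--Jacobi expansion}
\[
f(z,u,1)=\sum_{m\geq 0}\vartheta_m(u)q^m,\qquad q=e^{2\pi i z}.
\]
The quotient $X=\Gamma\backslash\BB$ has a smooth projective compactification $\oX$ whose boundary $\partial X$ is a disjoint union of abelian varieties \cite{Mok}. If $A$ is the component at our cusp and $L$ is its conormal bundle, then $\vartheta_m\in H^0(A,L^m)$.

\medskip
We will see that $\oX$, and hence $(A,L)$, has a model over a number field $E\subset\CC$, and that in each weight there is a basis of forms with all $\vartheta_m\in H^0(A_E,L^m)$. We say that such forms are \emph{defined over $E$}. We always take $E$ to contain the \emph{adjoint trace field}
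\[
k=\QQ(\tr\Ad g : g\in\Gamma).
\]
This field is a commensurability invariant, and a nonuniform lattice is arithmetic precisely when $k=\QQ$ and the adjoint traces are integers \cite[\S 12]{DM}.

Spread $(A,L)$ out over a ring of $S$-integers of $E$. For an unramified prime $v\notin S$ above $p$, let $v(\vartheta_m)$ be the largest $j$ for which $p^{-j}\vartheta_m$ is integral at $v$. We say that $v$, or $p$, \emph{occurs in the denominators} of $f$ if some $v(\vartheta_m)$ is negative. A different integral model affects only finitely many $v$. We ask whether the following are equivalent for $f\neq0$:
\begin{eqnarray*}
&&\mbox{(a) only finitely many primes occur in the denominators of $f$;}\\
&&\mbox{(b) $\Gamma$ is arithmetic.}
\end{eqnarray*}
This paper proves the equivalence for every $\Gamma$ and identifies the primes that occur.

\medskip
The question comes from dimension one. Franc and Mason \cite{FM} showed that the non-modular solutions of a second order modular differential equation have the primes of an arithmetic progression in their denominators. They deduced Mason's conjecture on unbounded denominators for $2$-dimensional representations. That conjecture has since been proved in general by Calegari, Dimitrov and Tang \cite{CDT}; see \cite{Guo} for a quantitative form. Their theorem separates congruence from noncongruence subgroups of $\SL_2(\ZZ)$. For both kinds of subgroup only finitely many primes occur, by Eisenstein's theorem, so the infinitely many primes of \cite{FM} are a different phenomenon.

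Wolfart \cite{Wo} found the same phenomenon for non-arithmetic triangle groups, and Movasati and Shokri \cite{MS} determined the primes in that case. M\"oller and Zagier \cite{MZ} studied the corresponding expansions on Teichm\"uller curves. All of this work starts from an explicit differential equation or a given family of varieties.

In higher dimension, algebraicity and integrality of Fourier--Jacobi expansions on congruence groups belong to the theory of Shimura varieties \cite{Sh}, \cite{Lan}. We know of no earlier result on denominators for non-arithmetic $\Gamma$. Such lattices exist \cite{DM}, \cite{DPP} and have not been classified. A general criterion for arithmeticity of another kind, in terms of totally geodesic subvarieties, is due to Bader, Fisher, Miller and Stover \cite{BFMS} and to Baldi and Ullmo \cite{BU}.

\medskip
Like \cite{BU}, we begin with the Hodge structures on the Galois conjugates of $V$. The cusp forces them to come from abelian varieties, so at each good prime a Frobenius permutes the conjugates. The use of Frobenius to prove integrality of a $q$-parameter goes back to Dwork \cite{Dw}; see also \cite{KSV}, and \cite[\S7]{Fa2} for an induction similar to our Proposition \ref{propint}. When Frobenius moves $k$, we compute the resulting poles of the coefficients of $f$. They are given by derivatives of $f$ along a nilpotent vector field, and Zariski density of $\Gamma$ prevents these derivatives from vanishing.

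\medskip
Our results are as follows.

\begin{thm}\label{thm1}
Let $f\neq0$ be defined over $E$. For all but finitely many primes $v$ of $E$, exactly one of the following holds:
\begin{enumerate}
\item $v$ occurs in the denominators of $f$;
\item the prime of $k$ below $v$ has degree one.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm2}
Let $f\neq 0$ be \emph{any} automorphic form of positive weight on $\Gamma$. Then $\Gamma$ is arithmetic if and only if $(A,L)$ has a model over a finitely generated subring of $\CC$ over which every $\vartheta_m$ is defined.
\end{thm}

\begin{rmk}
For non-arithmetic $\Gamma$, the rational primes that occur have density $1-1/[k':\QQ]\geq 1/2$, where $k'$ is the normal closure of $k$. Up to a finite set, they depend neither on the form nor on the cusp. By Margulis's arithmeticity theorem, balls are the only Hermitian symmetric domains with non-arithmetic irreducible lattices. The disc is therefore the only such domain on which the implication from (a) to (b) remains undecided.
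\end{rmk}

The proof also locates each power of $p$.

\begin{thm}\label{thm3}
Suppose that $\Gamma$ is not arithmetic and that $f\neq0$ is defined over $E$. To almost every prime $v\mid p$ of degree $>1$ on $k$ one can attach a positive integer $\mu_v$, bounded in terms of $\Gamma$, with the following property. For each $j\geq1$ there is a constant $b_j$ such that, for all but finitely many of these $v$, the least $m$ with $v(\vartheta_m)\leq -j$ satisfies
\[
j\mu_vp\leq m\leq j\mu_vp+b_j,\qquad v(\vartheta_m)=-j.
\]
Consequently, if $d(M)$ is the least common denominator of $\vartheta_0,\dots,\vartheta_M$, then $d(M)^{1/M}\to\infty$.
\end{thm}

\section{A family of abelian varieties}\label{S2}
The elements of $\Gamma_\infty$ have the form
\begin{equation}\label{heis}
(z,u)\mapsto\bigl(z+t+i\,\overline{\ell}\cdot u+\tfrac i2|\ell|^2,\ u+\ell\bigr),\qquad t\in\mathbb{R},
\end{equation}
where $\ell$ runs through a lattice $\Lambda\subset\CC^{n-1}$ and $A=\CC^{n-1}/\Lambda$. The translation $z\mapsto z+1$ acts on $V$ as $1+N$, where $Ny=(y_n,0,0)$.

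We regard $V$ as a local system on $X$. Near $A$, the canonical extension of the associated flat bundle is generated by the sections $\exp(zN)y$. The tautological line bundle extends to a subbundle $\omega$, generated by
\begin{equation}\label{taut}
(z,u,1)=\exp(zN)(0,u,1).
\end{equation}
The forms of weight $w$ are the sections of $\omega^w$ on $\oX$.

\begin{prop}\label{propab}
There are a CM field $K\subset\CC$ containing $k$ and an abelian scheme $\mathcal{A}\to X$ with an action of $\OO_K$ such that the following hold.
\begin{enumerate}[(a)]
\item The first complex cohomology of the fibres is the local system $\bigoplus_{\sigma:K\to\CC}V_\sigma$. Here $V_\tau=V$ for the inclusion $\tau$, and $V_\sigma$ is the conjugate of $V$ by $\sigma$.
\item Let $\HH=\bigoplus\HH_\sigma$ be the canonical extension to $\oX$ of the first de Rham cohomology, with Hodge subbundle $\Fil=\bigoplus\Fil_\sigma$. Then $\Fil_\tau=\omega$, and $0\neq\Fil_\sigma\neq\HH_\sigma$ for every $\sigma$.
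\item The Kodaira--Spencer map $\kappa:T_{\oX}(-\log\partial X)\to\Hom(\omega,\HH_\tau/\omega)$ is an isomorphism.
\item All of these objects are defined over a number field.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: an integral variation.} This step follows Simpson \cite{Si} and is also in \cite{BU}. The group $\Gamma$ is Zariski dense in $\SL(V)$ by Borel's density theorem, and $H^1(\Gamma,\mathfrak{sl}(V))=0$ because $n\geq2$ \cite{GR}. Consider an irreducible local system on a smooth quasi-projective variety, with trivial determinant and unipotent monodromy at infinity, whose traceless endomorphisms have vanishing $H^1$. We use two theorems about it. Its traces lie in the ring of integers of a number field \cite{EG}. It also underlies a polarized complex variation of Hodge structure \cite{Si}, \cite[Ch.~10]{Moc}, which is unique up to renumbering \cite[1.13]{De2}.

Put $K=\QQ(\tr g:g\in\Gamma)$. It contains $k$, since $\tr\Ad g=\tr g\,\tr g^{-1}-1$. The central simple $K$-algebra spanned by $\Gamma$ contains the rank one element $N$, so it is split. Hence $V$ has a $K$-form with a $\Gamma$-stable $\OO_K$-lattice.

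The two theorems apply to every conjugate $V_\sigma$. In particular each $V_\sigma$ has an invariant nondegenerate hermitian form, so $\overline{\sigma(\tr g)}=\sigma(\tr g^{-1})$ for all $\sigma$. As $V$ is not self-dual, $K$ is a CM field. For each pair $\{\sigma,\overline\sigma\}$, number the Hodge types of $V_\sigma$ as $(r,1-r)$ and give $V_{\overline\sigma}$ the conjugate structure. On $V_\tau$ we use the tautological variation. This gives an integral variation of weight one. The invariant skew-hermitian forms over $K$ make up a line over the real subfield of $K$. The trace of one with the appropriate sign at each real place is a polarization.

\medskip
\emph{Step 2: only the types $(1,0)$ and $(0,1)$ occur.} Let $F(z,u)$ be the Hodge filtration on $V_\sigma$. By Schmid's theorems \cite{Sch}, the limit
\[
F_\infty(u)=\lim_{\operatorname{Im}z\to\infty}\exp(-zN)F(z,u)
\]
exists, is holomorphic in $u$, and satisfies Griffiths transversality. It induces polarized variations on the graded pieces of $\im N\subset\ker N\subset V_\sigma$, and $N$ has type $(-1,-1)$. Renumber so that the line $V_\sigma/\ker N$ has type $(1,1)$. The same then holds for $\overline\sigma$, and $\im N$ has type $(0,0)$.

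Put $Q=\ker N/\im N$ and fix $\epsilon\in V_\sigma\setminus\ker N$. The group $\Gamma_\infty$ acts trivially on the three graded pieces. The element (\ref{heis}) sends $\epsilon$ to $\epsilon+\beta(\ell)$ modulo $\im N$, where the image of $\beta:\Lambda\to Q$ \emph{spans} $Q$ over $\CC$. These statements are visible in (\ref{heis}) for $\sigma=\tau$, and they are preserved by conjugation.

The variation on $Q$ lives on the compact variety $A$ and has trivial monodromy, so it is constant. Modulo $\im N$, the space $F^1_\infty(u)$ contains a vector $\epsilon+h(u)$, with $h(u)\in Q/F^1Q$ uniquely determined. We have $h(u+\ell)=h(u)+\beta(\ell)$. By transversality, $h$ is constant modulo $F^0Q$. Therefore $\beta(\Lambda)\subset F^0Q$, and so $F^0Q=Q$. (This is the simplest case of the description of unipotent variations in \cite{HZ}.)

Thus $F^0V_\sigma=V_\sigma$ for every $\sigma$. By Hodge symmetry the only types are $(1,0)$ and $(0,1)$. Both occur in each $V_\sigma$, because the limit has pieces of types $(1,1)$ and $(0,0)$. A polarized integral variation of these types on a smooth variety is the first cohomology of an abelian scheme \cite[4.4.3]{De1}. This proves (a) and (b). Part (c) follows on differentiating (\ref{taut}) with respect to $z$ and $u$, at each cusp.

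\medskip
\emph{Step 3: descent.} Spread out $(\oX,\partial X,\mathcal{A})$ and the $\OO_K$-action over a smooth irreducible $\overline\QQ$-variety. Shrink the base until the family is topologically locally trivial and $\kappa$ is an isomorphism on every fibre. Let $\oX'$ be a fibre over a $\overline\QQ$-point. It carries the same local system as $\oX$, so its Hodge line defines a period map $X'\to X$ which is an isomorphism on fundamental groups.

By the nilpotent orbit theorem, $q$ and $u$ extend holomorphically across each boundary component of $\oX'$, and $q$ vanishes simply there. The period map therefore extends to $\oX'\to\oX$. This map is \'etale because $\kappa$ is an isomorphism, and so it has degree one. We replace $\mathcal{A}$ by the family on $X'$.
\end{proof}

Since the traces are integral, $\Gamma$ is arithmetic if and only if $k=\QQ$. From now on $E$ is a Galois number field that contains $K$ and over which everything in the Proposition is defined. Enlarging $E$ does not affect our theorems. The section (\ref{taut}) restricts to a nowhere vanishing section $e$ of $\omega|_A$. We scale the isomorphism $V_\tau\cong V$ so that $e$ is defined over $E$.

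\begin{lem}\label{lemgoursat}
Let $\sigma:K\to\CC$ be an embedding.
\begin{enumerate}[(a)]
\item If $\sigma$ is the identity on $k$, then on a finite \'etale cover of $\oX$ the filtered connection $\HH_\sigma$ is isomorphic, over $\overline\QQ$, to $\HH_\tau$ or to its dual.
\item Otherwise $\Gamma$ is Zariski dense in $\PGL(V_\tau)\times\PGL(V_\sigma)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Goursat's lemma, the Zariski closure is either the whole product or the graph of an isomorphism. The two adjoint traces agree on $\Gamma$ in the second case and only then. In that case $V_\sigma$ is $V\otimes\chi$ or $V^\vee\otimes\chi$ with $\chi^{n+1}=1$. The character $\chi$ is unramified along $\partial X$, since the local monodromy is unipotent. The Hodge filtrations correspond, by uniqueness. Finite \'etale covers and spaces of horizontal sections are defined over $\overline\QQ$.
\end{proof}

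\section{Expansions along a curve}\label{S3}
In this Section we express the $\vartheta_m$ in terms of the connection on $\HH$. Fix $a\in A$ and a nonzero normal vector $\xi$ at $a$, so that $\vartheta_m(\xi)$ is a number. We use the following notation.
\begin{enumerate}
\item[---] $t_1,\dots,t_n$ are local coordinates at $a$, with $A=\{t_1=0\}$ and $dt_1(\xi)=1$.
\item[---] Each $\HH_\sigma$ is given a local basis beginning with a basis of $\Fil_\sigma$. The connection matrix is $\Omega=\Omega_1\,dt_1/t_1+\sum_{i\geq2}\Omega_i\,dt_i$, and $R=\Omega_1(a)$ is nilpotent.
\item[---] A \emph{curve} $\gamma$ is given by $t_1=qx_1(q)$ and $t_i=x_i(q)$ for $i\geq2$, where $x=(x_i)$ is a vector of formal power series with $x(0)=(1,0,\dots,0)$. From here on $q$ denotes the parameter on the curve. Two curves \emph{agree modulo $q^m$} if their vectors $x$ do.
\item[---] The \emph{fibre} $\gamma_\xi$ is the curve $(z,u)=(z_0+\zeta,u_0)$, $q=e^{2\pi i\zeta}$, where $(z_0,u_0)$ is chosen so that the normal vector is $\xi$.
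\end{enumerate}

Write $\gamma^*\Omega=\Omega_\gamma\,dq/q$. There is a unique matrix of power series $Y=\sum Y_mq^m$ with
\begin{equation}\label{ode}
q\frac{dY}{dq}+\Omega_\gamma Y=YR,\qquad Y_0=1.
\end{equation}
Indeed, (\ref{ode}) expresses $(m+\ad R)Y_m$ in terms of $Y_0,\dots,Y_{m-1}$ and of $x$ modulo $q^{m+1}$. We view $Y$ as an isomorphism $\HH_a[[q]]\to\gamma^*\HH$. It is a direct sum of blocks
\[
Y_\sigma=\begin{pmatrix}*&*\\P_\sigma&*\end{pmatrix},
\]
where $P_\sigma$ measures the failure of $Y_\sigma$ to preserve $\Fil_\sigma$.

For a convergent curve, the sections $\exp(\zeta N)y$ with $y\in V_\sigma$ form a basis of $\gamma^*\HH_\sigma$ in which the connection has constant matrix. Their values at $q=0$ depend only on $\xi$. If we use these values to identify $\HH_{\sigma,a}$ with $V_\sigma$, then
\begin{equation}\label{flat}
Y_\sigma y=\exp(\zeta N)y
\end{equation}
in flat coordinates, \emph{whatever the curve}. In particular, (\ref{taut}) shows that $P_\tau=0$ on the fibre. The next lemma recovers the fibre from this property.

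\begin{lem}\label{lemstep}
Let $x,Y$ belong to the fibre, and let $x',Y'$ belong to a curve with $x-x'\equiv\eta q^m\pmod{q^{m+1}}$, where $m\geq1$. Put $\Omega(\eta)=\sum\eta_i\Omega_i(a)$. Then, modulo $q^{m+1}$,
\[
Y\equiv Y'-\Omega(\eta)q^m,\qquad P'_\tau\equiv\kappa(\eta)q^m.
\]
In particular $\gamma_\xi$ is defined over $E(\xi)$.
\end{lem}
\begin{proof}
Flatness gives $(\partial\Omega_1/\partial t_i)(a)=[R,\Omega_i(a)]$ for $i\geq2$. Hence
\[
\Omega_{\gamma_\xi}-\Omega_{\gamma'}\equiv(m+\ad R)\Omega(\eta)q^m \pmod{q^{m+1}},
\]
and the first congruence follows from (\ref{ode}). The second is its lower left block at $\tau$. Since $\kappa$ is an isomorphism, we may take $x'$ to be a truncation of $x$ and solve for $\eta$. Induction on $m$ gives the last assertion.
\end{proof}

Now let $f$ be a form of weight $w$. Its $i$th derivative as a function on $V$ is a section $D^if$ of $\omega^{w+i}\otimes(\HH_\tau^\vee)^{\otimes i}$. The operator $D$ has an algebraic description. On the total space of $\omega$ minus its zero section, the covariant derivative of the tautological section identifies the logarithmic tangent bundle with the pullback of $\HH_\tau$, by Proposition \ref{propab}(c). Under this identification $D$ is the connection. So $D$ is defined over any ring over which $\HH_\tau$, $\omega$ and $\kappa^{-1}$ are defined, and it preserves the powers of the ideal sheaf $I$ of $A$.

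For $y\in\HH_{\tau,a}=V$ near $e=(z_0,u_0,1)$, put
\[
\Psi(q,y)=f(\exp(\zeta N)y)=\sum_{m\geq0}\Psi_m(y)q^m,\qquad
\Psi_m(y)=y_n^{-w}\,\vartheta_m(y'/y_n)\,e^{2\pi imy_0/y_n}.
\]
Thus $\Psi_m(e)=\vartheta_m(\xi)$. We treat $\Psi$ as a power series in $q$ and $y-e$.

\begin{lem}\label{lemtaylor}
\begin{enumerate}[(a)]
\item For any curve $\gamma$ and any generator $\mathbf{x}$ of $\gamma^*\omega$ with $\mathbf{x}(0)=e$,
\begin{equation}\label{taylor}
\Psi(q,y)=\sum_{i\geq0}\frac1{i!}\,D^if(\mathbf{x})\bigl((Y_\tau y-\mathbf{x})^{\otimes i}\bigr).
\end{equation}
\item The part of $\Psi_m$ of degree $i$ in $y-e$ is $1/i!$ times the value at $\xi$ of $D^i\vartheta_m$, where $D$ acts on the graded pieces $I^m/I^{m+1}$.
\item The form $f$ lies in $H^0(\oX_E,\omega^w)$ if and only if all $\vartheta_m$ lie in $H^0(A_E,L^m)$.
\end{enumerate}
\end{lem}
\begin{proof}
The series for $\Psi$ shows that $f$ is a holomorphic function on the total space of $\HH_\tau$ near $e$. Its derivatives in the fibre directions, taken along $\omega$, are the $D^if$. By (\ref{flat}), we have $\Psi=f(Y_\tau y)$ on any convergent curve, and (\ref{taylor}) is Taylor's formula. The case of formal curves follows by truncation.

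For (b), apply (\ref{taylor}) to the single term $\vartheta_m(u)e^{2\pi imz}$, which is a section of $I^m\omega^w$ near $A$, and reduce modulo $q^{m+1}$. Finally, (\ref{taylor}) shows that the injective map $f\mapsto(\vartheta_m)_m$ commutes with $\operatorname{Aut}(\CC/E)$. This gives (c).
\end{proof}

Zariski density supplies the two nonvanishing statements that we need.

\begin{lem}\label{lemmu}
Suppose that $\sigma$ is not the identity on $k$. Then there is an integer $\mu_\sigma\geq1$ such that $P_\sigma\equiv0\pmod{q^{\mu_\sigma}}$ on every fibre, while $P_\sigma\not\equiv0\pmod{q^{\mu_\sigma+1}}$ on the fibre through some $\xi_\sigma$ defined over $\overline\QQ$.
\end{lem}
\begin{proof}
Let $\mathfrak{r}\subset\mathfrak{sl}(V_\tau)\oplus\mathfrak{sl}(V_\sigma)$ be the space of vector fields tangent to the graph of the period map $\Fil_\sigma$, which goes from $\BB$ to a Grassmannian. This space is stable under $\Gamma$, so it is an ideal by Lemma \ref{lemgoursat}(b).

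Suppose that $P_\sigma=0$ on every fibre. By (\ref{flat}), $\exp(-zN)\Fil_\sigma(z,u)$ is then independent of $z$, so $(N,N)\in\mathfrak{r}$. Hence $\mathfrak{r}$ contains $0\oplus\mathfrak{sl}(V_\sigma)$. These vertical fields cannot all be tangent to a graph, because the Grassmannian has positive dimension.

So the least order $\mu_\sigma$ of $P_\sigma$ over all fibres is finite. The coefficient of $q^{\mu_\sigma}$ depends holomorphically on $\xi$, and algebraic points are dense.
\end{proof}

We put $\mu_\sigma=\infty$ if $\sigma$ is the identity on $k$. For an endomorphism $Z$ of a vector space, let $\partial_Z$ denote the linear vector field $y\mapsto Zy$.

\begin{lem}\label{lemZ}
Let $f\neq0$ and $j\geq1$. If $Z\in\operatorname{End}(V)$ is nilpotent and nonzero, then $\partial_Z^{\,j}\Psi\neq0$.
\end{lem}
\begin{proof}
Fixing $\zeta$ and conjugating $Z$ by $\exp(\zeta N)$, we reduce to showing that $\partial_Z^{\,j}f\neq0$. The set of $Z$ with $\partial_Z^{\,j}f=0$ is Zariski closed and stable under conjugation by $\Gamma$, hence by $\SL(V)$. If it contains a nonzero nilpotent element, then it contains every nilpotent element of rank one. This gives $y_i^{\,j}(\partial/\partial y_l)^jf=0$ for all $i\neq l$, so $f$ is a polynomial. But $f$ is homogeneous of negative degree.
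\end{proof}

\section{Frobenius and denominators}\label{S4}
Fix $f\neq0$ defined over $E$. Enlarge $E$ so that the points $\xi_\sigma$ and the data of Lemma \ref{lemgoursat}(a) are defined over it. Because its local monodromy is unipotent, $\mathcal{A}$ extends to a semi-abelian scheme over $\oX$ \cite[Ch.~V, \S6]{FC}. Spread out all of these objects over a ring of $S$-integers of $E$, where $S$ contains the ramified primes. We choose $S$ so that $\oX$ and $\partial X$ are smooth, all of our isomorphisms remain isomorphisms, and $f$ is an integral section of $\omega^w$.

Let $v\notin S$ lie above $p$, where $p$ exceeds every finite $\mu_\sigma$. Put $\FF=\overline{\FF}_p$ and $W=W(\FF)$. Embed $E$ in $W[1/p]$ by means of $v$, and embed $W[1/p]$ in $\CC$ over $E$, so that Section \ref{S3} applies. Set
\[
\sigma=\Fr_v^{-1}\circ\,\tau,\qquad \mu=\mu_v=\mu_\sigma .
\]
Then \emph{$\mu=\infty$ exactly when $v$ has degree one on $k$.}

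Let $a\in A(W)$, let $\xi$ generate the normal line at $a$ over $W$, and choose coordinates and bases over $W$. Since $A$ is smooth, $v(\vartheta_m)$ is the minimum of $v(\vartheta_m(\xi))$ over all such $\xi$. Call a curve \emph{integral} if $x\in W[[q]]^n$. For an integral curve, (\ref{ode}) shows that
\begin{equation}\label{triv}
Y\mbox{ is integral modulo }q^p.
\end{equation}

Let $\varphi$ be the endomorphism of $W[[q]]$ which is Frobenius on $W$ and sends $q$ to $q^p$. We use the following fact from logarithmic Dieudonn\'e theory (\cite[Ch.~VI]{FC}, \cite[Theorem 6.2]{Fa1}, \cite[\S1.3]{MP}). For a semi-abelian scheme over $W[[q]]$ that is abelian away from $q=0$, the logarithmic first de Rham cohomology $H$ has a functorial, horizontal, $\varphi$-semilinear Frobenius. Its linearization maps $\varphi^*(H+p^{-1}\Fil)$ isomorphically onto $H$.

Apply this along an integral curve. Frobenius commutes with $\OO_K$ and is semilinear, so it takes $\gamma^*\HH_\sigma$ to $\gamma^*\HH_\tau$. Its matrix there is $B\Delta$, where $B$ is invertible over $W[[q]]$ and $\Delta$ is diagonal, with entries $p$ on $\Fil_\sigma$ and $1$ elsewhere. By horizontality, $C=Y_\tau^{-1}B\Delta\,\varphi(Y_\sigma)$ satisfies
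\[
q\frac{dC}{dq}+R_\tau C-pC\varphi(R_\sigma)=0.
\]
As $R$ is nilpotent, $C$ is constant, and so $C=B(0)\Delta$. We obtain
\begin{equation}\label{frob}
Y_\tau=B\cdot\Delta\,\varphi(Y_\sigma)\,\Delta^{-1}\cdot B(0)^{-1}.
\end{equation}
Conjugation by $\Delta$ divides the block $\varphi(P_\sigma)$ by $p$ and introduces no other denominator.

\begin{prop}\label{propint}
The fibre $\gamma_\xi$ and its matrix $Y_\tau$ are integral modulo $q^{p\mu}$, and $v(\vartheta_m)\geq0$ for $m<p\mu$. In particular, if $\mu=\infty$ then $v$ does not occur in the denominators of $f$.
\end{prop}
\begin{proof}
Suppose that $x$ and $Y_\tau$ are integral modulo $q^m$, where $1\leq m<p\mu$. Let $\gamma'$ be an integral curve that agrees with the fibre modulo $q^m$, and put $m'=\min(m,\mu)$.

Modulo $q^{m'}$, the matrix $Y'_\sigma$ is integral and $P'_\sigma$ vanishes. For finite $\mu$ this follows from (\ref{triv}) and Lemma \ref{lemmu}. For $\mu=\infty$ it follows from the same two properties of $Y'_\tau$ and from Lemma \ref{lemgoursat}(a), because finite \'etale covers split over $W[[q]]$.

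By (\ref{frob}), $Y'_\tau$ is integral modulo $q^{pm'}$, and $pm'\geq m+1$. In Lemma \ref{lemstep} it follows that $\kappa(\eta)$ is integral, and hence so is $\eta$. That lemma then shows that $x$ and $Y_\tau$ are integral modulo $q^{m+1}$. This completes the induction.

On the fibre we may take $\mathbf{x}=Y_\tau e$ and $y=e$ in (\ref{taylor}). This gives $\sum\vartheta_m(\xi)q^m=f(Y_\tau e)$, which is integral modulo $q^{p\mu}$.
\end{proof}

We next compute the poles that appear beyond this range.

\begin{prop}\label{proppole}
Suppose that $\mu$ is finite. Let $j\geq1$ and $r\geq0$ satisfy $p>j+r$ and $p\geq(j+1)\mu$.
\begin{enumerate}[(a)]
\item We have $v(\vartheta_m)\geq-\lfloor m/p\mu\rfloor$ for $m<(j+1)p\mu$.
\item There is a matrix $Z$ over $\FF$ with $Z^2=0$ such that, for $0\leq i<p$,
\[
p^j\,\Psi_{jp\mu+i}\equiv\frac1{j!}\,\partial_Z^{\,j}\Psi_i\pmod{p,\ (y-e)^{r+1}}.
\]
Moreover $Z\neq0$ if the coefficient $\pi$ of $q^\mu$ in the block $P_\sigma$ of the fibre is nonzero modulo $p$.
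\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal{R}$ be the ring of series $\sum c_mq^m\in W[1/p][[q]]$ with $v(c_m)\geq-\lfloor m/p\mu\rfloor$ for all $m<(j+1)p\mu$. Writing $s=q^{p\mu}/p$, we get a ring homomorphism
\[
\mathcal{R}\to\FF[q,s]/(q^p,s^{j+1}),\qquad
\sum_m c_mq^m\mapsto\sum_{l\leq j}\ \sum_{i<p}\overline{p^lc_{lp\mu+i}}\;s^lq^i .
\]

By Proposition \ref{propint} there is an integral curve $\gamma'$ that agrees with the fibre modulo $q^{p\mu}$. Then $P'_\sigma\equiv\pi q^\mu\pmod{q^{\mu+1}}$, and $\varphi(Y'_\sigma)$ is integral modulo $q^{p^2}$ by (\ref{triv}). So (\ref{frob}) shows that $Y'_\tau$ has entries in $\mathcal{R}$ and that its image is $U(1+sZ)$, where
\[
U\equiv B\,B(0)^{-1},\qquad Z\equiv B(0)\begin{pmatrix}0&0\\\varphi(\pi)&0\end{pmatrix}B(0)^{-1}\pmod p .
\]
This $Z$ has square zero, and it vanishes only if $\pi\equiv0\pmod p$.

Modulo $q^{p\mu}$, the vector $Y'_\tau e$ is integral and lies in $\gamma'^*\omega$. Choose an integral generator $\mathbf{x}$ of $\gamma'^*\omega$ congruent to it. Then $Y'_\tau y-\mathbf{x}$ lies in the ideal generated by $q^{p\mu}$ and $y-e$ over $W[1/p]$. Let $T$ be the Taylor polynomial of $f$ at $\mathbf{x}$ of degree $j+r$. Its coefficients are in $W[[q]]$, because $p>j+r$. By (\ref{taylor}),
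\[
\Psi(q,y)\equiv T(Y'_\tau y)\pmod{q^{(j+1)p\mu},\ (y-e)^{r+1}}.
\]
Hence the terms of $\Psi$ of degree at most $r$ in $y-e$ have coefficients in $\mathcal{R}$. Taking $y=e$ and letting $\xi$ vary proves (a).

Let $G(y)$ be the polynomial $T(Uy)$ over $\FF[q]/(q^p)$. Since $Y'_\tau e\equiv\mathbf{x}\pmod{q^p}$, formula (\ref{taylor}) shows that $G$ is the reduction modulo $(p,q^p)$ of the terms of $\Psi$ of degree at most $j+r$ in $y-e$. The flow of $\partial_Z$ is $y\mapsto(1+sZ)y$. Therefore the image of $T(Y'_\tau y)$ is
\[
G\bigl((1+sZ)y\bigr)=\sum_{l\leq j}\frac{s^l}{l!}\,\partial_Z^{\,l}G(y).
\]
Comparing coefficients of $s^jq^i$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $j$. There are finitely many possibilities for $\sigma$, so we may fix it too and take $\xi=\xi_\sigma$. We use coordinates and bases over $E$; these are integral at almost all $v$. By Lemmas \ref{lemstep} and \ref{lemmu}, $\pi$ is a fixed nonzero matrix over $E$. So the matrix $Z$ of Proposition \ref{proppole} is nonzero for almost all $v$.

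For a variable matrix $Z$, the coefficients of $\partial_Z^{\,j}\Psi$ as a series in $q$ and $y-e$ are homogeneous polynomials in $Z$ over $E$. By Lemma \ref{lemZ} they have no common zero on the projective variety $Z^2=0$. The same is then true of finitely many of them, say those of degree at most $b_j$ in $q$ and at most $r$ in $y-e$. By the Nullstellensatz it remains true modulo almost every $v$.

Proposition \ref{proppole}(b) now shows that for almost all $v$ there is an index $m=jp\mu+i$, with $i\leq b_j$, such that some Taylor coefficient of $\Psi_m$ of degree at most $r$ has valuation $-j$. Since $r<p$, Lemma \ref{lemtaylor}(b) gives $v(\vartheta_m)\leq-j$. By Proposition \ref{proppole}(a), no index below $jp\mu$ has valuation $\leq -j$, and no index below $(j+1)p\mu$ has valuation $<-j$. This proves the first assertion.

Let $\delta>0$ be the density of primes that do not split completely in $k$, and let $\mu^*$ be the largest finite $\mu_\sigma$. For each $j$, the power $p^j$ divides $d(M)$ for all such $p\leq(M-b_j)/j\mu^*$ outside a finite set. Chebotarev's theorem gives
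\[
\liminf_{M\to\infty}\frac{\log d(M)}{M}\geq\frac{\delta}{\mu^*}\sum_{j\leq J}\frac1j
\]
for every $J$, and the second assertion follows.
\end{proof}

Theorem \ref{thm1} follows from Proposition \ref{propint} and the case $j=1$ of Theorem \ref{thm3}.

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $f=\sum c_if_i$, where the $f_i$ are linearly independent forms defined over $E$ and $c_1\neq0$. If $\Gamma$ is arithmetic, then $k=\QQ$. By Theorem \ref{thm1}, the $f_i$ have coefficients over a ring of $S$-integers, and we adjoin the $c_i$ to this ring.

Conversely, suppose that all $\vartheta_m$ are defined over a finitely generated ring $\mathcal{S}$, for some model of $(A,L)$. Enlarge $\mathcal{S}$ so that it contains our ring of $S$-integers, the $c_i$ and $c_1^{-1}$, and so that the given model is the base change of ours. Choose an $\OO_E$-algebra homomorphism $\psi:\mathcal{S}\to\overline\QQ$. The nonzero form $\sum\psi(c_i)f_i$ has coefficients over $\psi(\mathcal{S})$, so only finitely many primes occur in its denominators. By Theorem \ref{thm1}, almost every prime of $k$ has degree one. Hence $k=\QQ$ and $\Gamma$ is arithmetic.
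\end{proof}

\section{Final remarks}
When $k$ is abelian, Theorem \ref{thm1} produces arithmetic progressions of the kind found in \cite{FM}. For example, the Appell--Lauricella hypergeometric system with weights $\frac1{12}(3,3,3,3,5,7)$ has as its projective monodromy group a nonuniform, non-arithmetic lattice acting on the $3$-ball, with $k=\QQ(\sqrt3)$ \cite{DM}. Take any nonzero form of positive weight with algebraic coefficients on a neat lattice commensurable with this one. Apart from finitely many, the primes in its denominators are exactly those congruent to $5$ or $7$ modulo $12$.

The denominators here behave differently from the nearly squarefree ones observed in \cite{FM}, since by Theorem \ref{thm3} a further power of $p$ appears near each small multiple of $\mu_vp$. A version of that theorem which is uniform in $j$ should give $\log d(M)\gg M\log M$. We have not proved this.

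\medskip
The method says nothing about the finitely many excluded primes, and it does not settle the case $n=1$. Fuchsian groups deform, and Proposition \ref{propab} fails for most of them. We do not know whether an arbitrary Fuchsian lattice with a cusp must be arithmetic when its modular forms, after rescaling $q$, have only finitely many primes in their denominators.

\end{document}
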